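\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bs}{\boldsymbol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\re}{Re}
\title{\textbf{The Gelfand-Tsetlin basis for noncompact spin chains with an arbitrary complex simple symmetry group}}
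\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gelfand-Tsetlin basis for noncompact spin chains whose symmetry group is an arbitrary complex simple Lie group $G$. Each site carries a unitary representation $\cH_P$ of the Yangian by difference operators, labelled by a tuple $P$ of polynomials. The unitary principal series of $SL(n,\C)$ and minimal representations of the other groups are particular cases. We prove that $\cH_P\otimes\cH_Q$ is unitarily equivalent to $\cH_{PQ}$ and that the equivalence is unique up to a phase. Hence, for every $G$ and every length of the chain, the Gelfand-Tsetlin basis is orthogonal and complete, with simple spectrum and an explicit measure. The proof is an induction on the number of quantum numbers, each of which is added by a Mellin-Barnes integral. As a consequence we obtain unitary $G$-invariant solutions of the Yang-Baxter equation with a spectral parameter for all $G$, including the exceptional groups.
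\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

The basis found by I.M.~Gelfand and M.L.~Tsetlin \cite{GT} links the representation theory of $gl_n(\C)$ with quantum integrable systems. By the work of M.L.~Nazarov and V.O.~Tarasov \cite{NT}, it diagonalizes the commutative subalgebra of the Yangian generated by the corner quantum minors. In this form its definition applies to a spin chain, that is, to a tensor product of representations of the Yangian. It also applies to any simple Lie algebra $\g$, with the Cartan currents in place of the minors.

For unitary representations of a complex group the spectrum is continuous. One then has to construct the eigenfunctions, find the spectral measure and prove completeness. For the principal series of $gl_n(\C)$, Gauss-Givental integrals for the eigenfunctions were obtained in \cite{VDKU,Val}. P.V.~Antonenko \cite{Ant} found Mellin-Barnes integrals and orthogonality relations for one site and $n=3,4$, and raised the questions of arbitrary rank and of completeness. The motivation comes from separation of variables for spin chains, which in higher rank rests on the Gelfand-Tsetlin basis \cite{RV}. Completeness for $SL(2,\C)$ chains of any length was proved by A.N.~Manashov \cite{Man}. R-operators in infinite-dimensional representations are known for $SL(n,\C)$ \cite{DM10} and for special representations of the orthogonal and symplectic groups \cite{CDI,IKK}. These constructions use explicit L-operators of a classical group.

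The aim of this paper is to solve the spectral problem for chains of any length and any simple $\g$. A general representation of $\g$ does not extend to the Yangian. We therefore start from the difference operators of A.~Gerasimov, S.~Kharchev, D.~Lebedev and S.~Oblezin \cite{GKLO} and let them act on a Hilbert space together with their antiholomorphic adjoints. Hilbert spaces of this kind occur in the sphere quantization of Coulomb branches \cite{Gai}. We call these representations the principal series of the Yangian. The main result, Theorem~\ref{thm_main}, says that a tensor product of principal series representations is again one principal series representation. The Gelfand-Tsetlin basis, its completeness and the R-operators (Theorem~\ref{thm_R}) all follow from it.

The algebraic counterpart of this statement is known: the coproduct of shifted Yangians \cite{FKPRW} descends to the algebras of difference operators \cite{KLLPW}. This does not provide an operator between the Hilbert spaces. We build such an operator by adding one quantum number at a time. The elementary step is the complex version of the Mellin-Barnes recursion of S.~Kharchev and D.~Lebedev \cite{KL}, whose kernel is familiar from $SL(2,\C)$ chains \cite{DMV}. It implements a localization isomorphism of the kind found by J.~Kamnitzer, K.~Pham and A.~Weekes \cite{KPW}.

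The obstacle to iterating this step is that the coproduct of shifted Yangians is not coassociative. Since the Cartan matrix is positive definite, the steps can be ordered so that the associator is always either trivial or the exponential of one simple root generator. This exponential is a unitary operator. Associators for a one-dimensional middle factor were studied by H.~Zhang \cite{Zh}.

Section~\ref{sec_def} contains the definitions and the two theorems. In Section~\ref{sec_formulas} we state the formulas needed for one step of the induction. In Section~\ref{sec_induction} the induction is carried out and the theorems are proved. The auxiliary statements are proved in the Appendices.

\section{Definition of the Gelfand-Tsetlin basis}\label{sec_def}

\subsection{Yangian of $\g$}

Let $\g$ be a complex simple Lie algebra with simple roots $\alpha_i$, and let $G$ be the simply connected group. Put $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$ and $d_i=(\alpha_i,\alpha_i)/2$, normalized by $\min d_i=1$. Put $r=\max d_i$.

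For a coweight $\mu$ write $\mu_i=\langle\mu,\alpha_i\rangle$. The shifted Yangian $Y_\mu$ is generated by $e_{i,k},f_{i,k}$ $(k\geq0)$ and by the commuting coefficients of the series
\[
\xi_i(u)=\sum_k\xi_{i,k}u^{-k-1}=u^{\mu_i}\exp\left(h_iu^{-1}+t_iu^{-2}+\dots\right).
\]
The relations are $[e_{i,k},f_{j,l}]=\delta_{ij}\xi_{i,k+l}$, the Serre relations,
\[
[X_{i,k+1},e_{j,l}]-[X_{i,k},e_{j,l+1}]=\tfrac12(\alpha_i,\alpha_j)(X_{i,k}e_{j,l}+e_{j,l}X_{i,k}),\qquad X=\xi,e,
\]
and the same with $f$ in place of $e$ and the opposite sign on the right. The Yangian is $Y=Y_0\supset U(\g)$. The subalgebra generated by the $\xi$'s and $e$'s is denoted by $Y_\mu^{\geq}$, and that generated by the $\xi$'s and $f$'s by $Y_\mu^{\leq}$.

Put $e_i=e_{i,0}$ and $f_i=f_{i,0}$. Define $w_i,s_i$ by $h_j=\sum_i(\alpha_j,\alpha_i)w_i$ and $t_j=\sum_i(\alpha_j,\alpha_i)s_i$. Then
\begin{equation}\label{ws}
\begin{aligned}
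&[w_i,e_{j,k}]=\delta_{ij}e_{j,k},&&[s_i,e_{j,k}]=\delta_{ij}e_{j,k+1},\\
&[w_i,f_{j,k}]=-\delta_{ij}f_{j,k},&&[s_i,f_{j,k}]=-\delta_{ij}f_{j,k+1},\qquad [f_i,f_{i,1}]=d_if_i^2 .
\end{aligned}
\end{equation}
Thus $e_i,f_i,w_i,s_i$ generate $Y_\mu$. We call them the basic generators.

We use the coproduct $\Delta:Y_\mu\to Y\otimes Y_\mu$ of \cite[Theorems 4.8, 4.12]{FKPRW}; see \cite[Section~2]{HZ} for all types. For a positive root $\gamma=\sum\gamma_i\alpha_i$ let $e_\gamma,f_\gamma$ be dual root vectors, written as iterated commutators of the $e_i$ and of the $f_i$. Superscripts indicate the tensor factor. Then
\begin{gather}
\Delta e_i=e_i^{(1)}+e_i^{(2)},\quad \Delta w_i=w_i^{(1)}+w_i^{(2)},\quad
\Delta s_i=s_i^{(1)}+s_i^{(2)}-\sum_{\gamma>0}\gamma_if_\gamma^{(1)}e_\gamma^{(2)},\label{cop_e}\\
\Delta f_{i,k}=f_{i,k}^{(2)}+\begin{cases}0,&k+\mu_i<0,\\ f_i^{(1)},&k+\mu_i=0,\\
f_{i,1}^{(1)}+f_i^{(1)}h_i^{(2)}+\sum_{\gamma>0}[f_i,f_\gamma]^{(1)}e_\gamma^{(2)},&k+\mu_i=1.\end{cases}\label{cop_f}
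\end{gather}
These formulas are given in \cite{FKPRW} for antidominant $\mu$. They hold for all $\mu$, because $\Delta$ commutes with the embeddings $Y_\mu\to Y_{\mu+\nu}$ ($\nu$ antidominant) that fix $e_{i,k},w_i,s_i$ and send $f_{i,k}$ to $f_{i,k-\nu_i}$. We also need the triangularity \cite[Section~2.3]{HZ}
\begin{equation}\label{triang}
\Delta Y_\mu^{\leq}\subset Y^{\leq}\otimes Y_\mu,\qquad \Delta\xi_i(u)=\xi_i(u)\otimes\xi_i(u)+\dots,
\end{equation}
where the omitted terms lie in $Y^{\leq}\otimes Y_\mu^{\geq}$ and have nonzero weight in the first factor.

\subsection{Principal series representations}

Let $\Lambda_\C$ be the set of pairs $\bs a=(a,\bar a)\in\C^2$ with $a-\bar a\in\mathbb Z$. Complex conjugation is denoted by $*$, not by the bar. A number added to a pair is added to both components. Let
\[
\Lambda=\left\{\left(\tfrac k2+i\nu,-\tfrac k2+i\nu\right):k\in\mathbb Z,\ \nu\in\mathbb R\right\},\qquad \int D\bs a=\sum_k\int\frac{d\nu}{2\pi},
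\]
and transport this measure to $d\Lambda$ by scaling. On $d\Lambda_\C$ define
\[
\Gamma_d(\bs a)=d^{(a+\bar a)/d}\frac{\Gamma(a/d)}{\Gamma(1-\bar a/d)},\qquad \gamma_d(\bs a)=d^{-1}\Gamma_d(\bs a+d/2).
\]
The shifts $a\to a+d$ and $\bar a\to\bar a+d$ multiply $\Gamma_d$ by $a$ and by $-\bar a$. The function $\Gamma_d$ is holomorphic for $\re(a+\bar a)>0$ and grows polynomially in closed strips there. One has $|\gamma_d|=1$ on $d\Lambda$ and $\gamma_d(\bs a)\gamma_d(-\bs a)=(-1)^{(a-\bar a)/d}$.

A \emph{system} is a pair $(m,P)$. Here $m=\sum m_i\alpha_i^\vee$ with integers $m_i\geq0$, and $P=(P_i)$ is a tuple of monic polynomials such that every root $z$ of $P_i$ is the first component of a point $\bs z\in d_i\Lambda$. The shift of the system is the coweight with $\mu_i=\deg P_i-\langle m,\alpha_i\rangle$.

Introduce variables $\bs x_{ik}\in d_i\Lambda$, $1\leq k\leq m_i$. Let $\cH_m$ be the space of functions that are symmetric in $k$ for each $i$ and square integrable with respect to
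\begin{equation}\label{measure}
d\sigma(\bs x)=\prod_i\frac1{m_i!}\prod_{k<l}\left|\frac{x_{ik}-x_{il}}{d_i}\right|^2\prod_kD\bs x_{ik}.
\end{equation}
Put
\[
A_i(u)=\prod_k(u-x_{ik}),\qquad Z_i(u)=P_i(u)\prod_{j\neq i}\prod_{c=1}^{-a_{ji}}A_j\Big(u+d_j\big(c-\tfrac{1-a_{ji}}2\big)\Big).
\]
A \emph{gauge} is a factorization $Z_i=Z_i^+Z_i^-$ of the following kind. We split $P_i=P_i^+P_i^-$ into monic factors. For every edge $\{i,j\}$ of the Dynkin diagram we choose a sign, and put all factors $A_j$ into $Z_i^\pm$ and all factors $A_i$ into $Z_j^\mp$. The \emph{standard gauge} has $P^+=P$ and a choice for the edges fixed once and for all.

Let $T_{ik}$ be the shift $x_{ik}\to x_{ik}+d_i$ with $\bar x_{ik}$ fixed. For a polynomial $g(u)$ put
\[
e_i[g]=-\frac1{d_i}\sum_k\frac{g(x_{ik}-d_i/2)}{A_i'(x_{ik})}T_{ik}^{-1},\qquad f_i[g]=\sum_k\frac{g(x_{ik}+d_i/2)}{A_i'(x_{ik})}T_{ik}.
\]
By \cite{GKLO}, \cite[Appendix~B]{BFN} and \cite[Section~5]{NW}, the operators
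\begin{equation}\label{GKLO}
\xi_i(u)=\frac{Z_i(u)}{A_i(u-d_i/2)A_i(u+d_i/2)},\qquad e_{i,k}=e_i[u^kZ_i^+],\qquad f_{i,k}=f_i[u^kZ_i^-]
\end{equation}
satisfy the relations of $Y_\mu$. Let $\cA=\cA_{m,P}$ be the algebra they generate, and let $\cA^{\geq},\cA^{\leq}$ be the images of $Y_\mu^{\geq},Y_\mu^{\leq}$. Since the Cartan matrix is invertible, the coefficients of the $\xi_i(u)$ generate all symmetric polynomials in $x$.

The formal adjoint $a^\dagger$ is obtained by the antilinear anti-homomorphism $x\mapsto-\bar x$, $T\mapsto\bar T$, followed by conjugation with the Vandermonde determinants in $\bar x$. It involves only the barred variables, so $\cA^\dagger$ commutes with $\cA$. Put $\widehat\cA=\cA\cA^\dagger$.

Let $\cS=\cS_m$ be the space of entire functions on $\prod_i(d_i\Lambda_\C)^{m_i}$ with two properties. They decrease faster than any power when all $\re(x_{ik}+\bar x_{ik})$ stay bounded. Their values depend only on the multisets $\{x_{ik}\}_k$ and $\{\bar x_{ik}\}_k$. This space is dense in $\cH_m$ and invariant under $\widehat\cA$ (Appendix~\ref{app_K}).

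The space of \emph{smooth vectors} $\cD=\cD_{m,P}$ consists of those $\Phi\in\cH_m$ such that, for every $a\in\widehat\cA$, there is a vector $a\Phi\in\cH_m$ with
\[
\langle a^\dagger\eta|\Phi\rangle=\langle\eta|a\Phi\rangle\qquad\text{for all }\eta\in\cS .
\]
It is invariant under $\widehat\cA$ and complete in the seminorms $\|a\Phi\|$.

\begin{proposition}\label{prop_basic}
\textup{(a)} The spaces $\cD$ in different gauges, with their actions of $\widehat\cA$, are identified by multiplication by unimodular functions. In particular, if $Q$ divides $P^-$, then multiplication by
\begin{equation}\label{GammaQ}
\Gamma_Q(\bs x)=\prod_{i,k}\ \prod_{z:\,Q_i(z)=0}\gamma_{d_i}(\bs x_{ik}-\bs z)
\end{equation}
moves $Q$ from $P^-$ to $P^+$. The roots are counted with multiplicity.

\textup{(b)} One has $\langle a^\dagger\Psi|\Phi\rangle=\langle\Psi|a\Phi\rangle$ for all $\Psi,\Phi\in\cD$.

\textup{(c)} If $\mu=0$, then $\cH_m$ carries a unitary representation of $G$ that preserves $\cD$, and $X\in\g$ acts on $\cD$ by $X-X^\dagger$.
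\end{proposition}

The proof is in Appendices \ref{app_gauge} and \ref{app_flows}. If $\mu=0$, then $P$ determines $m$, and we call $P$ \emph{balanced}. We then write $\cH_P,\cD_P,\cA_P$ and call $\cH_P$ a \emph{principal series representation} of $Y$. Balanced tuples exist for every dominant $m$, and their product is balanced.

Here are two examples, justified at the end of Appendix~\ref{app_flows}. For $\g=sl_n$, $m_i=i$ and $\deg P_{n-1}=n$, one obtains the unitary principal series of $SL(n,\C)$ considered in \cite{Ant}, and the $\bs x_{ik}$ form a Gelfand-Tsetlin scheme. For $\g\neq sl_n$ and $m$ the coroot of the highest root, one obtains a representation annihilated by the Joseph ideal, that is, a minimal one.

\subsection{The Gelfand-Tsetlin basis}

Let $\mathcal M$ be a space with commuting actions of the elements $a\in Y_\mu$ and of their adjoints $a^\dagger$. We say that a linear map $V:\mathcal M\to\cH_m$ \emph{intertwines} if $V\mathcal M\subset\cD$, $Va=aV$ and $Va^\dagger=a^\dagger V$.

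A chain of length $N$ is the tensor product of principal series representations with tuples $P_{[1]},\dots,P_{[N]}$. The Yangian acts by the iterated coproduct $\Delta^{(N)}$ on the algebraic tensor product of the spaces of smooth vectors. The Gelfand-Tsetlin basis is the continuous basis of common eigenfunctions of the operators $\Delta^{(N)}\xi_i(u)$ and their adjoints.

\begin{theorem}\label{thm_main}
Let $\g$ be any complex simple Lie algebra, let $P_{[1]},\dots,P_{[N]}$ be balanced, and let $P$ be their product. There is a unitary operator
\[
U:\cH_{P_{[1]}}\otimes\dots\otimes\cH_{P_{[N]}}\longrightarrow\cH_P
\]
that intertwines on $\cD_{P_{[1]}}\otimes\dots\otimes\cD_{P_{[N]}}$. Every bounded operator that intertwines there is a multiple of $U$. The operator $U$ commutes with $G$.
\end{theorem}

In particular $U$ turns $\Delta^{(N)}\xi_i(u)$ into multiplication by the function in \eqref{GKLO}. Thus $(U\Phi)(\bs x)$ is the coefficient of $\Phi$ in the Gelfand-Tsetlin basis. The eigenvalues determine $\bs x$ up to permutations, so the spectrum is simple. The relations $UU^*=1$ and $U^*U=1$ express orthogonality and completeness with the measure \eqref{measure}, and the whole Yangian acts in this basis by \eqref{GKLO}. Formulas \eqref{recursion} and \eqref{UPQ} below give $U$ explicitly.

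Write $U_{P,Q}$ for the operator of Theorem~\ref{thm_main} with $N=2$, and put
\[
\check R_{P,Q}=U_{Q,P}^{-1}U_{P,Q}:\ \cH_P\otimes\cH_Q\to\cH_Q\otimes\cH_P .
\]

\begin{theorem}\label{thm_R}
The operators $\check R$ are unitary and commute with $G$. They satisfy $\langle\Delta(a)^\dagger\Psi|\check R\Phi\rangle=\langle\Psi|\check R\Delta(a)\Phi\rangle$ for $a\in Y$ and tensor products $\Psi,\Phi$ of smooth vectors. The relation
\begin{equation}\label{braid}
(\check R\otimes1)(1\otimes\check R)(\check R\otimes1)=(1\otimes\check R)(\check R\otimes1)(1\otimes\check R)
\end{equation}
holds for any three balanced tuples up to a constant phase, and exactly if the three tuples have the same degrees. For every balanced $P$ this gives $G$-invariant unitary operators $R(\bs v)$ on $\cH_P\otimes\cH_P$, $\bs v\in r\Lambda$, such that $R(0)$ is the permutation and
\begin{equation}\label{YBE}
R_{12}(\bs u-\bs v)R_{13}(\bs u)R_{23}(\bs v)=R_{23}(\bs v)R_{13}(\bs u)R_{12}(\bs u-\bs v).
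\end{equation}
\end{theorem}

\section{Formulas for induction on the number of quantum numbers}\label{sec_formulas}

To check that a map $V:\mathcal M\to\cH_m$ intertwines, we use its \emph{defects}
\[
W_a(\eta,\Phi)=\langle a^\dagger\eta|V\Phi\rangle-\langle\eta|Va\Phi\rangle,\qquad\eta\in\cS,\quad\Phi\in\mathcal M .
\]
They satisfy
\begin{equation}\label{cocycle}
W_{ab}(\eta,\Phi)=W_b(a^\dagger\eta,\Phi)+W_a(\eta,b\Phi).
\end{equation}
Hence $V$ intertwines if and only if the defects of the basic generators and of their adjoints vanish. A dense $\widehat\cA$-invariant subspace $\cD'\subset\cD$ of $\cH_m$ is called \emph{determining} if every bounded operator on $\cH_m$ that intertwines on $\cD'$ is a scalar.

Fix a node $i$ and omit it from the notation, so that $d=d_i$, $A=A_i$, $f=f_i$ and so on. Put $n=m_i$ and $m^+=m+\alpha_i^\vee$, and choose a gauge with $Z_i^-=1$. Let
\[
C(u)=\sum_k\prod_{l\neq k}\frac{u-x_l}{x_k-x_l}\,T_k .
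\]
Its leading coefficient is $f$. Its coefficients and the $f_{i,k}$ are linear combinations of each other over symmetric polynomials.

Let $\cL=L^2(d\Lambda)$, with variable $\bs p$. Let $q$ be the shift $p\to p+d$, and let $\cW$ be the algebra generated by $p$ and $q^{\pm1}$. The Mellin transform identifies $\cL$ with $L^2(\C^\times)$, where $q$ is the coordinate and $p=-d\,q\partial_q$. Put
\[
\cC=C_c^\infty(\C^\times)\subset\cL,\qquad \kappa=-(dq)^{-1},\qquad [p,\kappa]=d\kappa .
\]
Denote the variables of the node $i$ by $\bs y_1,\dots,\bs y_n$ in $\cH_m$ and by $\bs x_1,\dots,\bs x_{n+1}$ in $\cH_{m^+}$. For $\Phi\in\cS_m\otimes\cC$ define
\begin{equation}\label{K}
\begin{gathered}
(K\Phi)(\bs x)=\int d\sigma(\bs y)\,\cK(\bs x,\bs y)\,\Phi\Big(\bs y,\sum_k\bs x_k-\sum_l\bs y_l\Big),\\
\cK(\bs x,\bs y)=(-1)^{n\sum_l(y_l-\bar y_l)/d}\prod_{k,l}\Gamma_d(\bs x_k-\bs y_l).
\end{gathered}
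\end{equation}
The contours are translated so that $\re(y_l+\bar y_l)<\re(x_k+\bar x_k)$, and the density of $d\sigma$ is continued as a polynomial in $y,\bar y$. The variables of the other nodes are parameters.

\begin{lemma}\label{lem_K}
The operator $K$ maps $\cS_m\otimes\cC$ into $\cS_{m^+}$ and extends to a unitary operator $\cH_m\otimes\cL\to\cH_{m^+}$. There is an injective homomorphism $J:\cA_{m^+,P}\to\cA_{m,P}\otimes\cW$ such that $aK=KJ(a)$ and $a^\dagger K=KJ(a)^\dagger$. The image of $J$ and $q^{-1}$ generate $\cA_{m,P}\otimes\cW$. The map $J$ fixes $A_j(u)$ and $e_{j,k}$ for $j\neq i$, and
\begin{gather}
J(A(u))=(u-p)A(u)-C(u)q^{-1},\qquad J(C(u))=A(u)q,\label{JAC}\\
J(e_{i,k})=e_{i,k}+\res\Big(u^kZ_i(u)\,J(A(u+d/2))^{-1}A(u-d/2)^{-1}\Big)\kappa,\label{Je}
\end{gather}
where $\res$ is the coefficient of $u^{-1}$ at infinity.
\end{lemma}

This is proved in Appendices \ref{app_K} and \ref{app_unitary}. Let $\mu$ be the shift of $(m,P)$. Expanding \eqref{JAC} and \eqref{Je}, one obtains
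\begin{gather}
J(f)=q,\qquad J(w_j)=w_j+\delta_{ij}\frac pd,\qquad J(s_j)=s_j+\delta_{ij}\Big(\frac{p^2}{2d}-f\kappa\Big)+c_{ij},\label{Jws}\\
J(e)=e+\begin{cases}0,&\mu_i<0,\\ \kappa,&\mu_i=0,\\ (h+p-d/2)\kappa,&\mu_i=1,\end{cases}\label{Je0}
\end{gather}
where the constants $c_{ij}$ do not depend on $(m,P)$.

We note some consequences. The derivation $\ad f_i$ is locally nilpotent. In a gauge with $Z_i^-=1$ the operator $f_i$ is essentially normal on $\cS$, which means that the closures of $f_i$ and $f_i^\dagger$ are mutually adjoint normal operators. Indeed, $\cS_m\otimes\cC$ is a core for $q$. The reflection $\bs x\to-\bs x$ exchanges the $e$'s and $f$'s up to constant factors, so the same statements hold for $e_i$ with $Z_i^+=1$. Finally, every $\cA_{m,P}$ embeds in a tensor power of $\cW$.

By Proposition~\ref{prop_basic}(a) we may use $K$ and these normal operators in any gauge. We write $q$ also for the normal operator $f_i$ on $\cH_{m^+}$. Put $a^{[0]}=a$ and $a^{[k+1]}=[a^{[k]},q]$. Fix a real function $\chi_0\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and let $\chi_\varepsilon(q)=\chi_0(\varepsilon\log|q|)$.

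\begin{lemma}\label{lem_q}
\textup{(a)} For $\chi\in\cC$ one has $\chi(q)\cD_{m^+,P}\subset K\,C_c^\infty(\C^\times;\cD_{m,P})\subset\cD_{m^+,P}$. On the middle space the algebra acts through $J$, and for $a\in\cA_{m^+,P}$ and $\Phi\in\cD_{m^+,P}$
\begin{equation}\label{Leibniz}
a\chi(q)\Phi=\sum_k\frac1{k!}(\partial^k\chi)(q)\,a^{[k]}\Phi .
\end{equation}

\textup{(b)} As $\varepsilon\to0$, one has $\chi_\varepsilon\Phi\to\Phi$ and $q^k(\partial^k\chi_\varepsilon)\Phi\to0$ for $k\geq1$. If the shift of $(m^+,P)$ is negative at the node $i$, then also $(\partial\chi_\varepsilon)\Phi\to0$.

\textup{(c)} The unitary operators $\exp(tf_i-t^*f_i^\dagger)$, $t\in\C$, preserve $\cD$ and have smooth orbits in it. They act on $\cA$ by $\exp(t\ad f_i)$, and correspondingly on $\cA^\dagger$. The same holds for $e_i$.

\textup{(d)} If $\cD'$ is determining for $(m,P)$, then $K(\cD'\otimes\cC)$ is determining for $(m^+,P)$. In particular $\cD$ is always determining.
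\end{lemma}

The proof is in Appendix~\ref{app_flows}. The next statement compares the two ways of adding a quantum number to a tensor product. It is proved in Appendix~\ref{app_assoc}.

\begin{lemma}\label{lem_assoc}
Let $(m,P)$ have zero shift, and let $\langle m',\alpha_i\rangle\geq-1$. Suppose that $\Delta$ induces an injective homomorphism $\Delta':\cA_{m+m',P}\to\cA_P\otimes\cA_{m',1}$. Then, as homomorphisms $Y_{-m'-\alpha_i^\vee}\to\cA_P\otimes\cA_{m',1}\otimes\cW$,
\begin{equation}\label{assoc}
(\Delta'\otimes1)J=\theta\,(1\otimes J)\Delta,\qquad
\theta=\begin{cases}1,&\langle m',\alpha_i\rangle\geq0,\\ \exp\big(-\ad(\kappa f_i^{(1)})\big),&\langle m',\alpha_i\rangle=-1.\end{cases}
\end{equation}
\end{lemma}

The last statement relates the systems $(m,P)$ and $(m,1)$. In a gauge with $P^+=1$ we have $\cA_{m,P}\subset\cA_{m,1}$ and $\cD_{m,1}\subset\cD_{m,P}$, and the two systems have the same algebra $\cA^{\geq}$. Let $M=\prod_{i,k}T_{ik}^{-r/d_i}$ be the shift of all $x_{ik}$ by $-r$.

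\begin{lemma}\label{lem_M}
Let $P^+=1$.

\textup{(a)} One has $M\in\cA^{\geq}$. For every $a\in\cA_{m,1}$ one has $M^ca\in\cA_{m,P}$ for all large $c$.

\textup{(b)} Every $\Phi\in\cD_{m,P}$ is a limit of vectors $\Phi_\varepsilon\in\cD_{m,1}$ such that $a\Phi_\varepsilon\to a\Phi$ for all $a$ in $\cA^{\geq}$ and in $(\cA^{\geq})^\dagger$. Such a family also exists for a single operator $a=f_j$ or $a=f_j^\dagger$.
\end{lemma}

It is proved in Appendix~\ref{app_gauge}.

\section{Induction steps and proofs of the theorems}\label{sec_induction}

\subsection{Induction step from $m'$ to $m'+\alpha_i^\vee$}

We first take the second factor with all polynomials equal to $1$.

\begin{proposition}\label{prop_V}
Let $(m,P)$ have zero shift. For every $m'$ there is a unitary operator $V_{m,m'}:\cH_m\otimes\cH_{m'}\to\cH_{m+m'}$ that intertwines the action of $Y_{-m'}$ on $\cD_P\otimes\cD_{m',1}$ with its action in the system $(m+m',P)$. In the standard gauge $V_{m,m'}$ does not depend on the roots of $P$.
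\end{proposition}

\begin{proof}
Put $V_{m,0}=1$. Let $m''\neq0$. Since
\[
0<(m'',m'')=\sum_id_i^{-1}m_i''\langle m'',\alpha_i\rangle,
\]
there is a node $i$ with $m''_i>0$ and $k:=\langle m'',\alpha_i\rangle\geq1$. Fix such a node for each $m''$, and put $m'=m''-\alpha_i^\vee$. Then $\langle m',\alpha_i\rangle=k-2\geq-1$.

Suppose that $V_{m,m'}$ has been constructed. A difference operator that vanishes on a dense subspace of smooth vectors has an adjoint that vanishes on $\cS$, so it is zero. Hence $a\in Y_{-m'}$ acts by zero in the system $(m+m',P)$ exactly when $\Delta(a)$ acts by zero. So the hypothesis of Lemma~\ref{lem_assoc} holds.

Define a unitary operator $\Theta$ on $\cH_m\otimes\cH_{m'}\otimes L^2(\C^\times)$. For $k\geq2$ it is the identity. For $k=1$ it acts at the point $q$ by $\exp(-\kappa f_i+\kappa^*f_i^\dagger)$ in the first factor. By Lemma~\ref{lem_q}(c) it implements the automorphism $\theta$ of \eqref{assoc}. Put
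\begin{equation}\label{recursion}
V_{m,m''}=K\,(V_{m,m'}\otimes1)\,\Theta\,(1\otimes K^{-1}).
\end{equation}
This operator is unitary. It does not depend on the roots of $P$, because neither $K$ nor $f_i$ does in the standard gauge. We show that its defects vanish on $\cD_P\otimes\cD_{m'',1}$.

By \eqref{cop_f}, $\Delta(f_i)=f_i^{(2)}=q$. Let $\chi\in\cC$. By Lemma~\ref{lem_q}(a),(c) and the induction hypothesis, the three right factors of \eqref{recursion} map $\chi(q)\Phi$ into $C_c^\infty(\C^\times;\cD_{m+m',P})$. Formula \eqref{assoc} then gives
\begin{equation}\label{local}
W_a(\eta,\chi(q)\Phi)=0\qquad\text{for all }a .
\end{equation}

It remains to remove the cutoff. Let $a$ be one of $e_j,w_j,s_j$ ($j$ arbitrary) or $f_i$. The commutator $[e_i,f_i]=\xi_{i,0}$ equals $0$ or $1$, because the shift at $i$ is $-k<0$. Together with \eqref{ws} this shows that $\Delta(a)^{[2]}\in\C q^2$. By \eqref{Leibniz} and Lemma~\ref{lem_q}(b), $\Delta(a)\chi_\varepsilon\Phi\to\Delta(a)\Phi$. Hence $W_a=0$.

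Now let $a=f_j$ with $j\neq i$, and choose $c$ with $\Delta(a)^{[c+1]}=0$. The same formulas give $\Delta(a)\chi_\varepsilon q^c\Phi\to\Delta(a)q^c\Phi$. So $W_a(\eta,q^c\Phi)=0$ for all $\eta,\Phi$.

The element $b=e_{i,k-1}$ is a polynomial in $e_i$ and $s_i$, so $W_b=0$. It satisfies $[b,f_i]=1$ and $[b,a]=0$. By \eqref{cocycle}, $W_a(\eta,\Delta(b)\Phi)=W_a(b^\dagger\eta,\Phi)$. Therefore
\[
c\,W_a(\eta,q^{c-1}\Phi)=W_a(b^\dagger\eta,q^c\Phi)-W_a(\eta,q^c\Delta(b)\Phi)=0 .
\]
Descending in $c$ we obtain $W_a=0$. The adjoint generators are treated in the same way, with $\bar q$ and $\bar\partial$.
\end{proof}

\subsection{Induction step from $N$ sites to $N+1$ sites}

Let $(m,P)$ and $(m',Q)$ have zero shift. In the standard gauge put
\begin{equation}\label{UPQ}
U_{P,Q}=\Gamma_Q\,V_{m,m'}\,(1\otimes\Gamma_Q^{-1}).
\end{equation}
The two functions $\Gamma_Q$ are given by \eqref{GammaQ} in the variables of $\cH_{m+m'}$ and of $\cH_{m'}$. If $Q$ is moved to $Z^-$ on both sides, then \eqref{UPQ} becomes $V_{m,m'}$. We work in this gauge.

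Write $Q_j(u)=\sum_kQ_{j,k}u^k$. The basic generators of $(m',Q)$ and $(m+m',PQ)$ are obtained from those of $(m',1)$ and $(m+m',P)$ by one rule: $e_j$ is unchanged, constants depending on $Q$ are added to $w_j$ and $s_j$, and $f_j$ is replaced by $\sum_kQ_{j,k}f_{j,k}$. Since $\deg Q_j=\langle m',\alpha_j\rangle$, formula \eqref{cop_f} gives
\[
\Delta\sum_kQ_{j,k}f_{j,k}=f_j^{(1)}+\sum_kQ_{j,k}f_{j,k}^{(2)} .
\]
By this and \eqref{cop_e}, the operator $U_{P,Q}$ intertwines the actions of $Y$ on $\cD_P\otimes\cD_{m',1}$.

The coproduct of a basic generator of $Y$ contains in its second factor either only elements of $\cA^{\geq}$, or only $1$ and $f_j$. By Lemma~\ref{lem_M}(b), the defects therefore vanish on all of $\cD_P\otimes\cD_Q$. This space is $G$-invariant, so $U_{P,Q}$ commutes with the one-parameter subgroups of $G$, and hence with $G$.

If $U$ is the operator for $N$ sites with product $P$, then $U_{P,Q}(U\otimes1)$ is the operator for $N+1$ sites. This proves Theorem~\ref{thm_main} except for uniqueness.

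\subsection{Uniqueness of the basis}

It suffices to prove that $U(\cD_{P_{[1]}}\otimes\dots\otimes\cD_{P_{[N]}})$ is determining. For $N=1$ this is Lemma~\ref{lem_q}(d). Let $\cD'\subset\cD_P$ be determining and $G$-invariant. We show that the $G$-invariant space $U_{P,Q}(\cD'\otimes\cD_Q)$ is determining.

First, $\mathcal E_{m'}=V_{m,m'}(\cD'\otimes\cD_{m',1})$ is determining for $(m+m',P)$, for every $m'$. We use induction along \eqref{recursion}. For $\Phi\in\cD'$ and $\chi\in\cC$, the vector $\Theta^{-1}(\Phi\otimes\chi)$ is a compactly supported smooth function of $q$ with values in $\cD'$. It is thus a limit of elements of $\cD'\otimes\cC$ in $C_c^\infty(\C^\times;\cD_P)$. Hence the closure of $\mathcal E_{m''}$ in $\cD_{m+m'',P}$ contains $K(\mathcal E_{m'}\otimes\cC)$, which is determining by Lemma~\ref{lem_q}(d). Defects are continuous on smooth vectors, so $\mathcal E_{m''}$ is determining.

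Now let $m'$ correspond to $Q$, and pass to a gauge with all of $PQ$ in $Z^-$. Let $V$ be a bounded operator whose defects for $\cA_{PQ}$ and $\cA_{PQ}^\dagger$ vanish on $\mathcal E_{m'}\subset U_{P,Q}(\cD'\otimes\cD_Q)$. For $a\in\cA_{m+m',P}$ and large $c$, both $M^c$ and $M^ca$ lie in $\cA_{PQ}$ by Lemma~\ref{lem_M}(a). Then \eqref{cocycle} gives $W_a((M^\dagger)^c\eta,\Phi)=0$. Since $M^\dagger$ is invertible on $\cS$, we get $W_a=0$, and likewise $W_{a^\dagger}=0$. So $V$ is a scalar, and Theorem~\ref{thm_main} is proved.

\subsection{The Yang-Baxter equation}

The unitarity, $G$-invariance and intertwining property of $\check R$ follow from Theorem~\ref{thm_main} and Proposition~\ref{prop_basic}(b). Label three balanced tuples by $1,2,3$. The coproduct of $Y$ is coassociative, so uniqueness gives a phase $c_{123}$ with
\[
U_{123}:=U_{12,3}(U_{1,2}\otimes1)=c_{123}\,U_{1,23}(1\otimes U_{2,3}).
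\]
Consequently
\[
\check R\otimes1=U_{213}^{-1}U_{123},\qquad 1\otimes\check R=\frac{c_{132}}{c_{123}}\,U_{132}^{-1}U_{123}.
\]
The two sides of \eqref{braid} are thus equal to $U_{321}^{-1}U_{123}$ multiplied by
\begin{equation}\label{phases}
\frac{c_{231}}{c_{213}}\qquad\text{and}\qquad\frac{c_{132}\,c_{321}}{c_{123}\,c_{312}} .
\end{equation}

Substitute \eqref{UPQ} into the definition of $c_{123}$. The roots of the first tuple do not occur. The roots of the third occur only in outer factors that are the same on both sides. So, when the three degrees coincide, $c_{123}$ is a function of the middle tuple alone, and the two numbers \eqref{phases} are equal. In this case, with $V=V_{m,m}$,
\begin{equation}\label{Rexplicit}
\check R_{P,Q}=(1\otimes\Gamma_P)\,V^{-1}\,\frac{\Gamma_Q}{\Gamma_P}\,V\,(1\otimes\Gamma_Q^{-1}).
\end{equation}

For $\bs v\in r\Lambda$ put $P^v(u)=P(u-v)$. Translation of all variables by $\bs v$ identifies $\cH_{P^v}$ with $\cH_P$. It commutes with $G$ and twists the action of $Y$ by the Hopf automorphism $u\to u-v$. With this identification, let $R(\bs v)$ be $\check R_{P^v,P}$ followed by the permutation. By uniqueness, $\check R_{P^u,P^v}$ equals $\check R_{P^{u-v},P}$ up to a phase. This phase occurs once on each side of \eqref{braid}, so \eqref{YBE} follows. Theorem~\ref{thm_R} is proved.

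\section{Conclusion}

We have constructed the Gelfand-Tsetlin basis for spin chains in the principal series of the Yangian of any complex simple Lie algebra, and proved its orthogonality and completeness. The transform is given by \eqref{K}, \eqref{recursion} and \eqref{UPQ}. It is a finite product of the operators $K^{\pm1}$, Mellin transforms and multiplications by unimodular functions. The spectral measure is \eqref{measure}, and the R-operator is \eqref{Rexplicit}.

Two questions are not settled here. The first is whether the phase in \eqref{braid} equals $1$ for tuples of different degrees. The second is the spectrum of the transfer matrices of the closed chain for general $G$. By Theorem~\ref{thm_main} it can be studied in the single representation \eqref{GKLO}.

\appendix

\section{Derivation of formulas \eqref{JAC} and \eqref{Je}}\label{app_K}

\paragraph{The space $\cS$.} Let $\eta\in\cS$. The functions $e_i[g]\eta$ and $f_i[g]\eta$ can only have simple poles at $x_{ik}=x_{il}$. The two residues there cancel, because the two shifted points have the same multisets. The multiset property of the result need only be checked for a transposition of two unequal numbers $x_{ik},x_{il}$, at a generic point where it is defined. There it permutes the terms of the sum. Decay follows from the Cauchy estimate. The adjoints are treated in the same way, so $\cS$ is invariant.

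The relation $\langle a^\dagger\eta|\eta'\rangle=\langle\eta|a\eta'\rangle$ on $\cS$ follows by moving contours term by term, since the measure cancels the denominators.

The space $\cS$ contains the product of $\prod_{i,\,k<l}\sin^2(\pi(x_{ik}-x_{il})/d_i)$ with any symmetric function that is a Gaussian times a polynomial on finitely many connected components and zero on the others. So $\cS$ is dense in $L^2$ with any polynomial weight. In particular, symmetric polynomials are essentially normal on $\cS$.

\paragraph{Formulas \eqref{JAC}.} Put $A(u)=\prod_l(u-y_l)$ and $B(u)=\prod_k(u-x_k)$. The kernel satisfies
\begin{equation}\label{kernel}
\begin{aligned}
&T_{x_k}\cK=A(x_k)\cK,&&T_{y_l}^{-1}\cK=-B(y_l)\cK,\\
&\bar T_{x_k}\cK=(-1)^n\bar A(\bar x_k)\cK,&&\bar T_{y_l}^{-1}\cK=(-1)^n\bar B(\bar y_l)\cK .
\end{aligned}
\end{equation}
The contours in \eqref{K} can be placed arbitrarily far to the left. So $K\Phi$ is entire, and no poles are crossed in the shifts below.

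The first equation of \eqref{kernel} gives $C(u)K=KA(u)q$ at the $n+1$ points $u=x_k$, and hence for all $u$.

To compute $KC(u)q^{-1}\Phi$, shift $y_l\to y_l-d$ in the $l$-th term. The Lagrange polynomial $\ell_l(u)=\prod_{k\neq l}(u-y_k)/(y_l-y_k)$ times the Vandermonde determinant does not depend on $y_l$. So the integrand of $K\Phi$ gets multiplied by $-\sum_l\ell_l(u)B(y_l)$. The first formula in \eqref{JAC} now follows from the interpolation identity
\[
B(u)=(u-p)A(u)+\sum_l\ell_l(u)B(y_l),\qquad p=\sum x_k-\sum y_l .
\]
With $\bar u=-u^*$ one has $A(u)^\dagger=(-1)^n\bar A(\bar u)$ and $C(u)^\dagger=\bar C(\bar u)$. So the second line of \eqref{kernel} gives the adjoint formulas in the same way.

The function $K\Phi$ depends only on the multisets, since $\cK$ does. In a given strip it is $O((1+|x|)^c)$ with $c$ independent of $\Phi$, and it decreases rapidly in the variables of the other nodes. By \eqref{JAC}, the product of $K\Phi$ with a symmetric polynomial is again of the form $K\Phi'$. Hence $K\Phi\in\cS_{m^+}$.

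\paragraph{Formula \eqref{Je}.} By \eqref{kernel},
\[
e[g]K\Phi=\int d\sigma(\bs y)\,\cK\sum_k\frac{g(x_k-d/2)}{B'(x_k)A(x_k-d)}\,\kappa\Phi .
\]
The residue theorem for $g(u)/(B(u+d/2)A(u-d/2))$ turns the sum into
\[
\res\frac{g(u)}{B(u+d/2)A(u-d/2)}-\sum_l\frac{g(y_l+d/2)}{B(y_l+d)A'(y_l)} .
\]
In the last sum use $T_{y_l}\cK=-\cK/B(y_l+d)$ and shift $y_l\to y_l-d$. Its contribution becomes $Ke[g]\Phi$. Taking $g=u^kZ_i$ gives \eqref{Je}.

\paragraph{The other nodes.} For $j\neq i$ the operators $A_j(u)$ and $e_{j,k}$ do not involve the node $i$. The operator $f_{j,k}$ involves it only through products $A(v+d)\cdots A(v+bd)$, where $b=-a_{ij}$ and $v$ is a variable of the node $j$ plus a constant. A direct computation gives
\[
[f,A(u)]=-d\,C(u),\qquad[f,C(u)]=0,\qquad A(u)C(u+d)=C(u)A(u+d).
\]
So a product $X_1(v+d)\cdots X_b(v+bd)$ with $s$ factors $C$ and $b-s$ factors $A$ is a nonzero constant times $(\ad f)^s$ applied to the product of the $A$'s. Substituting \eqref{JAC}, we see that $J(f_{j,k})$ is a $\cW$-linear combination of the elements $(\ad f)^sf_{j,l}$. In the same way $(\ad q)^bJ(f_{j,k})$ is a nonzero multiple of $q^bf_{j,k}$.

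Thus $J$ takes values in $\cA_{m,P}\otimes\cW$. From its image and $q^{-1}$ one recovers successively $A$, $p$, $C$, $e_{i,k}$ and $f_{j,k}$.

Appendix~\ref{app_unitary} proves that $K$ is unitary, using only \eqref{JAC} and its adjoint. It follows that $J$ is a well defined injective homomorphism. Taking adjoints on the dense space $K(\cS_m\otimes\cC)$ then gives $a^\dagger K=KJ(a)^\dagger$ for all $a$.

\section{Orthogonality and completeness for the operator $K$}\label{app_unitary}

We may ignore the other nodes. By scaling we may take $d=1$, since the powers of $d$ in $\cK$ are unimodular functions of $\bs x$ and of $\bs y$.

\paragraph{The relation $KK^*=1$.} Let $K_\varepsilon$ be the operator with kernel $\cK(\bs x+\varepsilon,\bs y)$, integrated over $\Lambda^n$. Moving the contour shows that $K_\varepsilon\Phi\to K\Phi$ locally uniformly as $\varepsilon\to0_+$.

We use the complex Gustafson integral \cite[Section~2.1]{DM20} in the following form. Let $\bs x,\bs x'\in\Lambda^{n+1}$ with $\sum\bs x_k=\sum\bs x_k'$, let $\varepsilon,\varepsilon'>0$ be small, and put $\lambda=\varepsilon+\varepsilon'$. Then
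\begin{equation}\label{Gustafson}
\int d\sigma(\bs y)\,\cK(\bs x+\varepsilon,\bs y)\,\cK(\bs x'+\varepsilon',\bs y)^*
=(-1)^{n\sum(x_k'-\bar x_k')}\frac{\prod_{k,l}\Gamma_1(\bs x_k-\bs x_l'+\lambda)}{\Gamma_1((n+1)\lambda)},
\end{equation}
and the integral converges absolutely.

Let $\eta$ be symmetric and smooth, with compact support in the set where the $\bs x_k$ are distinct. Then $\langle K_\varepsilon^*\eta|K_{\varepsilon'}^*\eta\rangle$ is the integral of $\eta(\bs x)^*\eta(\bs x')$ times \eqref{Gustafson} over the set $\sum\bs x_k=\sum\bs x'_k$. As $\lambda\to0$, one has $1/\Gamma_1((n+1)\lambda)\sim(n+1)\lambda$.

Near a given point, the singular factors are $(x_k-x_l'+\lambda)^{-1}$ for the pairs with $\bs x_k=\bs x_l'$ at that point. These pairs form a partial matching. If it is not perfect, it has at most $n-1$ pairs, and the differences are independent coordinates. The product of these factors then has a limit as a distribution, and the contribution tends to zero.

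For a perfect matching we use
\[
(n+1)\lambda\int2\pi\delta\Big(\sum t_k\Big)F(t)\prod_{k=1}^{n+1}\frac{dt_k}{2\pi(it_k+\lambda)}\longrightarrow F(0).
\]
To see this, write $(it+\lambda)^{-1}=\int_0^\infty e^{-\tau(it+\lambda)}d\tau$ and integrate along the direction $(1,\dots,1)$. The left side becomes the Fourier inversion integral for $F(0)$ with the extra factor $\exp(-\lambda\sum_k(\tau_k-\min\tau))$.

The remaining factors of \eqref{Gustafson} tend to $\prod_{k<l}|x_k-x_l|^{-2}$, because $\Gamma_1(\bs a)\Gamma_1(-\bs a)=(-1)^{a-\bar a}|a|^{-2}$ on $\Lambda$. Summing over the $(n+1)!$ matchings gives
\[
\langle K_\varepsilon^*\eta|K_{\varepsilon'}^*\eta\rangle\longrightarrow\|\eta\|^2\qquad(\varepsilon,\varepsilon'\to0).
\]
So $K_\varepsilon^*\eta$ converges in norm, its limit is $K^*\eta$, and $\|K^*\eta\|=\|\eta\|$. Hence $K$ is bounded and $KK^*=1$.

\paragraph{The relation $K^*K=1$.} We prove by induction on $n$ that a bounded operator on the space with $n$ variables is a scalar if its defects for $A,C,A^\dagger,C^\dagger$ vanish on $\cS\times\cS$. For $n=0$ the space is one-dimensional.

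Let $V$ be such an operator for $n+1$ variables. The defects of $K^*VK$ for $J(A),J(C)$ and their adjoints vanish on $\cS\otimes\cC$. Since $q$ is invertible on $\cC$, formula \eqref{cocycle} shows that they vanish for $q^{-1}$, and then for $A,C,p$ and the adjoints. The operators $p,q$ are essentially normal on $\cC$, and their spectral projections act irreducibly on $\cL$. Thus $K^*VK=V'\otimes1$, and $V'$ is a scalar by induction.

For $V=1$ this shows that the nonzero projection $K^*K$ equals $1$. Hence $K$ is unitary and every such $V$ is a scalar. Lemma~\ref{lem_K} is proved.

\section{The shift $M$ and the change of gauge}\label{app_gauge}

\paragraph{Proof of Lemma~\ref{lem_M}(a).} We pass to nonsymmetric functions, as in the work of A.~Weekes \cite{Wee}. Let $\mathsf v$ be the product of the Vandermonde determinants. Put $\mathsf D=\sum_\pi\pi\circ\mathsf v^{-1}$, where $\pi$ runs over $\prod_iS_{m_i}$. The polynomial ring has dual bases $g_\alpha,g_\alpha'$ over the symmetric polynomials, so that $\sum_\alpha g_\alpha\mathsf Dg_\alpha'=1$.

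Put $E_{ik}=Z_i^+(x_{ik}-d_i/2)T_{ik}^{-1}$. For polynomials $g,g'$, the operator $\mathsf DgE_{ik}g'$ acts on symmetric functions as $\sum_lG(x_{il})A_i'(x_{il})^{-1}E_{il}$, where $G$ is a polynomial with symmetric coefficients. So it belongs to $\cA^{\geq}$. Inserting $\sum g_\alpha\mathsf Dg'_\alpha$ between the factors, we see that the same holds for $\mathsf Dg$ times any product of the $E$'s.

Choose a linear order $o$ of all the variables, and multiply the operators $E_{ik}^{r/d_i}$ in this order. The product is $R_o(x)M$. Up to sign, the polynomial $R_o$ is a product of factors $x_a-x_b-c$, where $a$ precedes $b$ and $0<c<r$.

At any given point $x$, the order by increasing real parts gives $R_o(x)\neq0$. By the Nullstellensatz, $\mathsf v=\sum_og_oR_o$ for some polynomials $g_o$. Then $\sum_o\mathsf Dg_oR_oM$ is a nonzero multiple of $M$ on symmetric functions. Thus $M\in\cA^{\geq}$.

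Write $f_j\{g\}=f_j[gZ_j^-]$ with $Z_j^-$ taken in the system $(m,1)$. The algebra $\cA_{m,P}$ contains $M^cf_j\{P_jg\}$ and
\[
f_j\{P_jg\}M^c=M^cf_j\{(P_jg)(u+cr)\}.
\]
For large $c$ the polynomials $P_j(u)$ and $P_j(u+cr)$ are coprime, so $M^cf_j\{g\}\in\cA_{m,P}$ for all $g$. Conjugation by $M$ preserves $\cA^{\geq}$ and the span of the $f_j\{g\}$. The claim follows for products of these elements.

\paragraph{Proof of Proposition~\ref{prop_basic}(a).} Consider the change that moves from $Z_i^+$ to $Z_i^-$ either a divisor of $P_i$ or the factors of one edge $\{i,j\}$. Write $a_0,a_1$ for an operator before and after the change. Then $a_1=\Gamma^{-1}a_0\Gamma$ as difference operators, where
\[
\Gamma=\pm\prod_{k,z}\gamma_d(\bs x_{ik}-\bs z).
\]
In the first case $\bs z$ runs over the roots of the divisor, $d=d_i$, and the sign is $+$. In the second case $\bs z$ runs over the $\bs x_{jl}$, $d=\min(d_i,d_j)$, and the sign is $(-1)^{m_ia_{ij}\sum_l(x_{jl}-\bar x_{jl})/d_j}$.

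We show that multiplication by $\Gamma$ intertwines on the smooth vectors of the new gauge. The inverse change is of the same type after the reflection $\bs x\to-\bs x$, so this suffices. The defect $W_a(\eta,\cdot)$ vanishes if there are $\eta_k\in\cS$ such that
\begin{equation}\label{approx}
\eta_k\to\Gamma^{-1}\eta,\qquad a_1^\dagger\eta_k\to\Gamma^{-1}a_0^\dagger\eta\qquad\text{in }\cH_m .
\end{equation}

Put $G_s=\pm\prod\gamma_d(\bs z-\bs x_{ik}+s)$, with the sign for which $G_0=\Gamma^{-1}$. The function
\[
G_{s,t}=\frac1{i\sqrt{\pi t}}\int_{\re s'\gg0}G_{s+s'}\,e^{s'^2/t}\,ds',\qquad t>0,
\]
where the integral is over a vertical line, is entire and grows polynomially in strips. So $G_{s,t}\eta\in\cS$. In the region
\[
\re(z+\bar z-x_{ik}-\bar x_{ik})+d+2s>0\qquad\text{for all }k,z,
\]
the line can be moved to $\re s'=0$. There $G_{s,t}\to G_s$ as $t\to0$, with uniform polynomial bounds.

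Among the basic generators, only $f_i$ and $e_j$ shift the contour towards the boundary of this region, by $d_i$ and $d_j$. For the other basic generators and for symmetric polynomials, \eqref{approx} follows by dominated convergence with $s=0$.

If $a=f_i$ and $d_i=d$, the shifted contour lies in the region for every $s>0$. So we first let $t\to0$ and then $s\to0$. The $k$-th term of $a_1G_s\eta$ is $G_s$ times the $k$-th term of $a_0\eta$ times
\[
\prod_z\frac{x_{ik}-z+d/2}{x_{ik}-z+d/2-s}.
\]
The real part of each numerator lies in $\frac d2\mathbb Z$, so each ratio is bounded by $2$ for $s\leq d/4$. The same bound holds for the adjoint, and dominated convergence applies again. The case $a=e_j$, $d_j=d$ is the same.

This settles all changes except that of a multiple edge. By reflection we may assume that $d_i>d_j=d$, so that only $a=f_i$ and its adjoint remain. By the cases already proved, we may also assume that $Z_j^+=1$ before the change. Put
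\[
R=\prod_{k,l}\prod_{c=0}^{r-1}(x_{jl}-x_{ik}+d/2+cd).
\]
Then $R\Gamma^{-1}$ is a product of functions $\gamma_d$ whose first arguments are increased by $rd$. The smoothing argument applies to it and gives $W_a(R\eta,\cdot)=0$.

Let $b$ lie in the algebra generated by the $e_{j,k}$ and $A_j(u)$. Both $b$ and $b^\dagger$ have zero defect and commute with $a$. By \eqref{cocycle}, the space $\mathcal N=\{\eta:W_a(\eta,\cdot)=0\}$ is invariant under $b_0$. By Lemma~\ref{lem_M}(a) for the single node $j$, we may take $b_0=\prod_lT_{jl}^{-1}$.

So $\mathcal N$ contains $R_c\cS$ for all $c\geq0$, where $R_c$ is $R$ with all $x_{jl}$ shifted by $-cd$. These symmetric polynomials have no common zero, so $\mathcal N=\cS$. The same argument applies to $a^\dagger$.

\paragraph{Proof of Proposition~\ref{prop_basic}(b).} Each basic generator is essentially normal on $\cS$ in a suitable gauge. In that gauge $\cD$ lies in the domain of its closure. This gives the identity for the basic generators, and hence for all $a$.

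\paragraph{Proof of Lemma~\ref{lem_M}(b).} For $a=f_j$, change the gauge of the edges so that $Z_j^-=P_j$. This acts in the same way on $\cD_{m,P}$ and $\cD_{m,1}$. Let $\Gamma$ be the function that moves $P_j$ to $Z_j^+$. In the resulting gauge $\cS$ is a core for $f_j$, so $\Gamma\Phi$ is approximated by elements of $\cS$ in the graph norm. By \eqref{approx}, $\Phi$ is then approximated by elements of $\cS\subset\cD_{m,1}$. The same holds for $f_j^\dagger$.

For $\cA^{\geq}$, let $L$ be the self-adjoint operator such that $e^{sL}$, $s\in i\mathbb R$, is the translation of all $\bs x_{ik}$ by $s$. On $\cS$ one has $MM^\dagger=e^{-rL}$. The operators $\chi(L)$, $\chi\in C_c^\infty(\mathbb R)$, preserve $\cS$. The derivation $\ad L$ is locally nilpotent on $\widehat\cA_{m,1}$ and preserves $\cA^{\geq}$ and its adjoint.

For $a\in\widehat\cA_{m,1}$ put $a_k=(-\ad L)^ka$. By part (a), $b_k=(MM^\dagger)^ca_k\in\widehat\cA_{m,P}$ for large $c$. As functionals on $\cS$,
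\[
a\chi(L)\Phi=\sum_k\frac1{k!}\chi^{(k)}(L)a_k\Phi=\sum_k\frac1{k!}\chi^{(k)}(L)e^{crL}b_k\Phi\in\cH_m .
\]
So $\chi(L)\Phi\in\cD_{m,1}$. The first equality shows that $\Phi_\varepsilon=\chi_0(\varepsilon L)\Phi$ has the required properties.

\section{Functions of the operator $q$ and the action of $G$}\label{app_flows}

\paragraph{Proof of Lemma~\ref{lem_q}(a).} Identify $\cH_{m^+}$ with $L^2(\C^\times;\cH_m)$ by $K$, and let $\Phi\in\cD_{m^+,P}$. Formula \eqref{Leibniz} and its antiholomorphic version hold for functionals on $\cS_m\otimes\cC$.

Every element of $\cA_{m,P}\otimes\cW$ has the form $q^{-c}J(a)$, because $\ad q$ is locally nilpotent. So all products of such elements and their adjoints send $\chi\Phi$ to $L^2$. These products include the derivatives in $q$ and $\bar q$. By the Sobolev lemma, $\chi\Phi\in C_c^\infty(\C^\times;\cD_{m,P})$.

Conversely, let $\Psi$ lie in this space, let $\eta\in\cS_{m^+}$, and let $\chi=1$ near the support of $\Psi$. The first part applies to $\chi\eta$. By Proposition~\ref{prop_basic}(b) and integration by parts,
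\[
\langle a^\dagger\eta|\Psi\rangle=\langle J(a)^\dagger\chi\eta|\Psi\rangle=\langle\eta|J(a)\Psi\rangle .
\]
The same holds for adjoints, so $\Psi\in\cD_{m^+,P}$.

\paragraph{Proof of (b).} The first assertions follow from $\chi_\varepsilon\to1$ and $q^k\partial^k\chi_\varepsilon=O(\varepsilon)$. If the shift at $i$ is $-k<0$, then $b=e_{i,k-1}$ satisfies $[b,q]=1$.

Let $\omega_{\Psi,\Phi}$ be the density, with respect to $d^2q$, of the spectral measure of $q$ between two smooth vectors. It is smooth and integrable on $\C^\times$. By \eqref{Leibniz},
\[
\partial\omega_{\Psi,\Phi}=\omega_{\Psi,b\Phi}-\omega_{b^\dagger\Psi,\Phi},
\]
and similarly for $\bar\partial$. So all its derivatives are integrable on $\C^\times$. Integrating the mixed second derivative over a quadrant that avoids $0$ shows that it is bounded. Since $\int|\partial\chi_\varepsilon|^2d^2q=O(\varepsilon)$, the claim follows.

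\paragraph{Proof of (c).} If the node $i$ has no variables, then $f_i=0$. Otherwise take a gauge with $Z_i^-=1$, and put $u_t=\exp(tq-t^*q^\dagger)$ and $a_t=\exp(-t\ad q)a$.

Let $\mathcal T\supset\cA$ be the algebra defined by \eqref{GKLO} with all $Z_j^\pm=1$, and let $\cD(\mathcal T)\subset\cD$ be its space of smooth vectors. It is a tensor product of algebras for $sl_2$, and its shift at $i$ is negative. Parts (a) and (b) hold for it with the same proofs.

All basic generators $a$ of $\mathcal T$ satisfy $a^{[2]}\in\C q^2$. For $\Phi\in\cD(\mathcal T)$, part (a) gives $au_t\chi_\varepsilon\Phi=u_ta_t\chi_\varepsilon\Phi$, and by part (b) the right side tends to $u_ta_t\Phi$. The same holds for adjoints. So $u_t$ preserves $\cD(\mathcal T)$, and $au_t=u_ta_t$ there for all $a\in\mathcal T$.

Now let $a\in\cA$, $\Phi\in\cD$ and $\eta\in\cS$. Then $u_{-t}\eta\in\cD(\mathcal T)\subset\cD$, and
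\[
\langle a^\dagger\eta|u_t\Phi\rangle=\langle a_t^\dagger u_{-t}\eta|\Phi\rangle=\langle\eta|u_ta_t\Phi\rangle .
\]
Together with the adjoint identity this gives $u_t\Phi\in\cD$ and $au_t\Phi=u_ta_t\Phi$. The right side is smooth in $t$.

\paragraph{Proof of (d).} Let $V$ intertwine on $K(\cD'\otimes\cC)$. As in Appendix~\ref{app_unitary}, the defects of $K^{-1}VK$ on $(\cS_m\otimes\cC)\times(\cD'\otimes\cC)$ vanish for $q^{-1}$, and hence for all of $\cA_{m,P}\otimes\cW$ and the adjoints. So $K^{-1}VK=V'\otimes1$, where $V'$ intertwines on $\cD'$ and is a scalar. The last assertion follows by induction from $\cH_0=\C$.

\paragraph{Proof of Proposition~\ref{prop_basic}(c).} The derivations $\ad e_i,\ad f_i$ are locally nilpotent, so $G$ acts on $\cA$ by automorphisms. Consider a product of the unitary operators of Lemma~\ref{lem_q}(c). If the corresponding product in $G$ is trivial, the operator is a scalar by Lemma~\ref{lem_q}(d).

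This defines a projective unitary representation of $G$. It is continuous, because a suitable product of the root subgroups maps submersively onto an open subset of $G$. By Bargmann's theorem \cite{Bar} it lifts to a representation. The differential of the lift differs from $X\mapsto X-X^\dagger$ by a character of $\g$, and this character is zero.

\paragraph{The two examples.} They are not used in the proofs above. Localization at an ad-nilpotent element preserves the Gelfand-Kirillov dimension \cite[Chapter~4]{KrLe}. So $\cA_{m,P}$ has dimension $2\sum m_i$ by Lemma~\ref{lem_K}.

For $sl_n$ with $m_i=i$, formulas \eqref{GKLO} are the Gelfand-Tsetlin formulas \cite{GKL}. The algebra $\cA_P$ is the image of $U(gl_n)$, and the infinitesimal character is given by the roots $z_k$ of $P_{n-1}$. The diagonal torus acts by multiplication by characters, so $\cH_P$ is a representation of $GL(n,\C)$. It is irreducible by Lemma~\ref{lem_q}(d).

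Its Gelfand-Kirillov dimension is maximal, so it is an irreducible principal series representation \cite[Theorem~6.2]{Vog}. The parameters are $(z_k,\bar z_{\pi(k)})$ for some permutation $\pi$ that preserves the classes of the $z_k$ modulo $\mathbb Z$. Irreducibility means that $z_k-z_l$ and $\bar z_{\pi(k)}-\bar z_{\pi(l)}$ are never nonzero integers of the same sign \cite{Zhe}. Within a class one has $\bar z_k-\bar z_l=z_l-z_k$. So the parameters are the unitary ones $(z_k,\bar z_k)$.

If $m$ is the coroot of the highest root, then $2\sum m_i=2h^\vee-2$ is the dimension of the minimal nilpotent orbit. The kernel of $U(\g)\to\cA_P$ is completely prime and of infinite codimension. So its associated variety is the closure of that orbit. For $\g\neq sl_n$ the Joseph ideal is the only ideal with these properties \cite{GS}.

\section{Derivation of formula \eqref{assoc}}\label{app_assoc}

Denote the left and right sides of \eqref{assoc} by $\rho$ and $\tilde\rho$. The systems $(m',1)$ and $(m+m',P)$ have the same shift $\mu=-m'$, and $\mu_i\leq1$.

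\paragraph{The generators $e_j,w_j,s_j$.} Put $\Omega=\sum_{\gamma\neq\alpha_i}f_\gamma^{(1)}e_\gamma^{(2)}$ and omit the constants $c_{ij}$, which are the same on both sides. By \eqref{cop_e} and \eqref{Jws},
\begin{align}
\rho(s_j)&=s_j^{(1)}+s_j^{(2)}+[w_j^{(1)},\Omega]+\delta_{ij}\Big(\frac{p^2}{2d}-f^{(1)}e^{(2)}-\Delta(f)\kappa\Big),\label{rho_s}\\
(1\otimes J)\Delta s_j&=s_j^{(1)}+s_j^{(2)}+[w_j^{(1)},J\Omega]+\delta_{ij}\Big(\frac{p^2}{2d}-f^{(1)}J(e)-f^{(2)}\kappa\Big),\label{phi_s}
\end{align}
where $J$ acts on the second factor. If $\mu_i\leq0$, then $J\Omega=\Omega$ by \eqref{Je0}. In this case \eqref{cop_f} and \eqref{Je0} show at once that $\rho=\tilde\rho$ on $e_j,w_j,s_j$.

Let $\mu_i=1$. We omit the superscript of the first factor. By \eqref{ws},
\begin{equation}\label{theta}
\begin{gathered}
\theta(p)=p+d\kappa f,\qquad \theta\Big(\frac{p^2}{2d}\Big)=\frac{p^2}{2d}+f\Big(p-\frac d2\Big)\kappa+\frac d2\kappa^2f^2,\\
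\theta(e_j)=e_j+\delta_{ij}(\kappa h-d\kappa^2f),\qquad\theta(w_j)=w_j-\delta_{ij}\kappa f,\\
\theta(s_j)=s_j-\delta_{ij}\Big(\kappa f_{i,1}-\frac d2\kappa^2f^2\Big).
\end{gathered}
\end{equation}
In particular $\theta$ fixes $w_j+\delta_{ij}p/d$, and
\begin{equation}\label{theta_e}
\theta\big(e+(p-d/2)\kappa\big)=e+(h+p-d/2)\kappa .
\end{equation}
This gives $\rho=\tilde\rho$ on $w_j$ and $e_j$.

Identity \eqref{theta_e} holds in $U(\g)\otimes\cW$, and its right side is the expression for $J(e)$ in \eqref{Je0}. The term $(p-d/2)\kappa$ on the left drops out of iterated commutators. The elements $e_j,h_j$ of $Y_\mu$ satisfy the relations of the Borel subalgebra of $\g$. Hence
\[
J(e_\gamma)=\exp(-\kappa\ad f)e_\gamma\qquad(\gamma\neq\alpha_i),
\]
where $\ad f$ is computed in $\g$. The spans of these $e_\gamma$ and of the corresponding $f_\gamma$ are dual modules over $\ad f$. Therefore $\theta(J\Omega)=\Omega$.

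Now apply $\theta$ to \eqref{phi_s} and use \eqref{theta}. The terms with $\kappa^2f^2$ and with $f(p-d/2)\kappa$ cancel. The result is \eqref{rho_s} with $\Delta(f)$ replaced by
\[
f^{(2)}+f_{i,1}^{(1)}+f^{(1)}h^{(2)}+[f^{(1)},\Omega].
\]
By \eqref{cop_f} this is $\Delta(f)$. So $\rho=\tilde\rho$ on the $s_j$, and hence on all $e_{j,k}$.

\paragraph{The series $\xi_j(u)$.} Grade $\cA_P\otimes\cA_{m',1}\otimes\cW$ by the power of $\kappa$ minus the height of the weight in the first factor. By \eqref{JAC},
\[
J(\xi_j(u))=\xi_j(u)\zeta_j(u-p)+\sum_{k>0}b_k\kappa^k,
\]
where $\zeta_j$ does not depend on the system and the $b_k$ have coefficients in $\cA^{\leq}[p]$. By \eqref{JAC} and \eqref{Je}, only nonnegative powers of $\kappa$ occur in $J(\cA^{\geq})$. Also, $\theta-1$ raises the degree.

With \eqref{triang}, this shows that both $\rho(\xi_j(u))$ and $\tilde\rho(\xi_j(u))$ equal $\xi_j^{(1)}(u)\xi_j^{(2)}(u)\zeta_j(u-p)$ plus terms of positive degree.

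A coefficient of their difference commutes with $\rho(\sum_ls_l)$. The part of degree zero of this operator is multiplication by a nondegenerate quadratic polynomial in all the variables, including $p$, and its other parts have positive degree. The lowest component of the coefficient commutes with this polynomial, so it contains no shifts. It therefore has degree zero, and must vanish. Thus $\rho(\xi_j(u))=\tilde\rho(\xi_j(u))$.

\paragraph{The generators $f_j$.} Put $F=\tilde\rho(f_j)-\rho(f_j)$. Since $[e_{j,k},f_j]=\xi_{j,k}$, the element $F$ commutes with all $\rho(e_{j,k})$.

The map $\rho$ is an embedding of the algebra $\cA=\cA_{m+m'+\alpha_i^\vee,P}$. Both $\cA$ and the target are subalgebras of tensor powers of $\cW$. They are domains of finite Gelfand-Kirillov dimension, and so they have skew fields of fractions \cite[Chapter~4]{KrLe}.

In $\cA$ write $A_j(u+d_j/2)=\sum_{k=0}^na_ku^k$ with $a_n=1$. By \eqref{GKLO}, $\sum_ka_ke_{j,k+l}=0$ for all $l\geq0$. Taking the commutator with $F$ gives
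\[
\sum_{k<n}[F,\rho(a_k)]\,\rho(e_{j,k+l})=0 .
\]
The matrix $(e_{j,k+l})_{0\leq k,l<n}$ is a product of a Vandermonde matrix in the $x_{jc}-d_j/2$, a diagonal matrix of nonzero rational multiples of the $T_{jc}^{-1}$, and a Vandermonde matrix in the $x_{jc}+d_j/2$. So it has no nonzero left null vector over $\cA$, and it is invertible over the skew field of $\cA$.

Hence $F$ commutes with all $\rho(a_k)$, and so with $\rho(w_j)$. On the other hand $[\rho(w_j),F]=-F$. Thus $F=0$, and Lemma~\ref{lem_assoc} is proved.

\end{document}
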